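# Almost commuting matrices in the rank metric: pairs are stable, triples are not

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A,B$ be $n\times n$ matrices over any field whose commutator has rank $r$. We prove that they can be made to commute by perturbations of rank $O(n(r/n)^{1/23})$, and that invertibility can be preserved. In contrast, we construct triples of invertible matrices whose commutators have rank $O(\log n)$ and whose rank distance from every commuting triple is $\Omega(n)$. Hence $\mathbb Z^d$ and the polynomial ring in $d$ variables are rank-stable if and only if $d\le 2$. The proof for pairs uses Patel's description of persistence diagrams by subquotients of images.

## 1. Introduction

Suppose that $A_1,\dots,A_d\in M_n(F)$ satisfy $\operatorname{rk}[A_i,A_j]=o(n)$, where rk is the ordinary rank. Are there commuting matrices $A_i'$ with $\operatorname{rk}(A_i-A_i')=o(n)$? This is the rank-metric form of Halmos's problem on almost commuting matrices.

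### Previous results

Elek and Grabowski [EG] proved that the answer is yes over $\mathbb C$ when each $A_i$ is unitary or self-adjoint, and more generally when the tuple is closed under adjoints. They asked for a counterexample among arbitrary invertible matrices [EG, Remark 2].

Bauer, Blachar and Greenfeld [BBG] developed a general theory of rank-stability and proved that finite-dimensional algebras are rank-stable. They record the case of $\mathbb Z^d$ as open. Bachner [B1] likewise records the case of abelian Lie algebras as open. Glebsky and Rivera [GR, Theorem 8] showed that one cannot in general correct a pair while keeping one of its matrices fixed.

To my knowledge, the unrestricted problem was open for every $d\ge2$. We settle it for every $d$ and every field.

### New results

**Theorem A.** *There is an absolute constant $C$ with the following property. Let $F$ be any field, let $A,B\in M_n(F)$, and put $r=\operatorname{rk}[A,B]$. Then there are commuting $A',B'\in M_n(F)$ with*
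$$\operatorname{rk}(A-A')+\operatorname{rk}(B-B')\le C\,n\,(r/n)^{1/23}.$$
*If $A$ and $B$ are invertible, then $A'$ and $B'$ can be chosen invertible.*

The exponent is not optimized. Section 6 shows that it cannot exceed $1/2$.

**Theorem B.** *There is an absolute constant $c>0$ such that, for infinitely many $n$, there are unipotent $n\times n$ matrices $A_1,A_2,A_3$ with entries in $\{0,1\}$ that have the following properties over every field.*

1. *$[A_1,A_3]=[A_2,A_3]=0$ and $\operatorname{rk}[A_1,A_2]\le16\ln n$.*
2. *Every commuting triple $A_1',A_2',A_3'$ satisfies $\max_i\operatorname{rk}(A_i-A_i')\ge cn$. This remains true if the $A_i'$ have a different size and matrices are compared after padding with zeros.*

A finitely presented group or algebra is *rank-stable* if matrices that satisfy its relations up to rank $o(n)$ are within rank $o(n)$ of an exact solution, with padding allowed [BBG]. Appending identity matrices extends Theorem B to all $d\ge3$, so we obtain the following.

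**Corollary C.** *Over any field $F$, each of the group $\mathbb Z^d$, the algebra $F[x_1,\dots,x_d]$ and the $d$-dimensional abelian Lie algebra is rank-stable if and only if $d\le2$.*

### The idea from persistence

Patel [P] defines a persistence diagram without decomposing a module into indecomposables. He applies Möbius inversion to the classes of images in a Grothendieck group, and identifies each resulting multiplicity with an explicit subquotient [P, Proposition 7.1].

Apply this to a module $U$ over $F[x,y]$ and the sequence $U\xrightarrow{f}U\xrightarrow{f}\cdots$, where $f$ is irreducible. The multiplicity of bars of length $j$ is
$$[f^{j-1}U]-2[f^jU]+[f^{j+1}U]=[K_{j-1}/K_j],\qquad K_j=\ker f\cap\operatorname{im}f^j. \tag{1}$$
This multiplicity is represented by a module on the curve $f=0$.

For almost commuting matrices we have no module to decompose. However, the subquotients in (1) still exist, and polynomials still act on them up to small rank.

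The proof of Theorem A has three steps.

1. We reduce to a pair that almost satisfies one polynomial equation $g=0$ (Section 3).
2. We excise long "strips" along curves. The excision does not increase the rank of the commutator, so it can be repeated without limit (Section 4).
3. When no strip remains, all the multiplicities (1) are almost torsion. This produces a second equation coprime to $g$, and such a pair is easy to correct (Section 5).

Theorem B is proved independently in Section 7. All constants implicit in $O(\cdot)$ are absolute.

## 2. Preliminaries

Let $R=F[x,y]$, and let $R_t$ be the space of polynomials of degree at most $t$. A *pair* is a finite-dimensional space $V$ with two operators $x_V,y_V$. For a noncommutative polynomial $P$, write $P_V=P(x_V,y_V)$. For $p\in R$, define $p_V$ by writing every monomial in the order $x^ay^b$.

To prove both parts of Theorem A together, fix
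$$\theta\in\{1,\ xy\}.$$
Call a pair *exact* if its operators commute and $\theta_V$ is invertible. Let $\gamma(V)$ be the minimum of $\operatorname{rk}(x_V-A')+\operatorname{rk}(y_V-B')$ over all exact pairs $(A',B')$ on the space $V$. We must bound $\gamma(V)$ when $\theta_V$ is invertible.

Let $I_t$ be the space of noncommutative polynomials of degree at most $t$ whose image in $R$ is zero. Put
$$E_t(V)=\bigcap_{P\in I_t}\ker P_V,\qquad Z_t(V)=\sum_{P\in I_t}\operatorname{im}P_V .$$
Thus, in degrees at most $t$, we may compute commutatively on vectors of $E_t$, and also modulo $Z_t$.

**Lemma 1.** *If $\operatorname{rk}[x_V,y_V]\le r$, then $\operatorname{codim}E_t\le t^2r$ and $\dim Z_t\le t^2r$. In particular, $\operatorname{rk}P_V\le t^2r$ for $P\in I_t$.*

*Proof.* Suppose $v$ is killed by $[x_V,y_V]x_V^ay_V^b$ for all $a+b\le t-2$. These conditions define a subspace of codimension at most $t^2r$.

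We show by induction on length that reordering a word of length at most $t$ does not change its value on $v$. An adjacent transposition changes the value by $\pm u_V[x_V,y_V]u'_Vv$, where $u'$ has length at most $t-2$. By induction $u'_Vv=x_V^ay_V^bv$ for some $a+b\le t-2$, so the change is zero. Hence $v\in E_t$.

The assertion about $Z_t$ follows by transposition. ∎

The next lemma is a known result on locally linearly dependent operators [BŠ, MŠ]. We include a proof.

**Lemma 2.** *Let $S$ be a space of dimension $m\ge1$ with a linear map $S\to\operatorname{Hom}(X,Y)$, where $X,Y$ are finite-dimensional. Suppose every $v\in X$ is killed by some nonzero $s\in S$. Then some nonzero $s\in S$ acts with rank less than $m$.*

*Proof.* Suppose $F$ is finite. If all these ranks were at least $m$, then fewer than $|F|^m$ kernels, each of size at most $|X|/|F|^m$, would cover $X$. This is impossible.

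Suppose $F$ is infinite. Choose $v$ maximizing $\mu=\dim Sv<m$. Choose $s\ne0$ with $sv=0$, and a basis $s_1v,\dots,s_\mu v$ of $Sv$. For all $w\in X$ and $t\in F$,
$$s(v+tw)\wedge s_1(v+tw)\wedge\dots\wedge s_\mu(v+tw)=0.$$
The coefficient of $t$ shows that $sw\in Sv$. Thus $s$ has rank at most $\mu$. ∎

Write $p^\circ$ for the highest-degree homogeneous part of $p$.

**Lemma 3.** *Let $p,q\in R$ have degrees $e,D\ge1$, with $p^\circ,q^\circ$ coprime. Put $M=R/(p,q)$ and $\sigma=e+D-2$, and let $M_i$ be the image of $R_i$ in $M$.*

1. *Every element of $(p,q)$ of degree less than $D$ is a multiple of $p$.*
2. *We have $\dim M=eD$ and $M=M_\sigma$. There is a linear form $\tau$ on $M$ such that $\langle a,b\rangle=\tau(ab)$ is nondegenerate and $M_i^\perp=M_{\sigma-1-i}$.*

*Proof.* Write a nonzero $a\in(p,q)$ as $bp+cq$ with $\max(\deg bp,\deg cq)$ minimal. If this maximum exceeds $\deg a$, the leading forms cancel. Then $b^\circ=uq^\circ$ and $c^\circ=-up^\circ$ for some form $u$, and replacing $(b,c)$ by $(b-uq,c+up)$ lowers the maximum. Therefore both degrees are at most $\deg a$.

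This proves (1), and shows that $\operatorname{gr}M=R/(p^\circ,q^\circ)$. This graded complete intersection has Hilbert series $(1-t^e)(1-t^D)/(1-t)^2$. It is Gorenstein [E, Chapter 21], so multiplication pairs its degree $j$ and degree $\sigma-j$ parts perfectly into its one-dimensional degree $\sigma$ part. Any $\tau$ with kernel $M_{\sigma-1}$ therefore satisfies (2). ∎

**Parameters.** In Sections 3–5, $V$ is a pair of dimension $n$ with $\theta_V$ invertible and $r=\operatorname{rk}[x_V,y_V]\ge1$. Fix an integer $k\ge2$ and put
$$L=2k^2,\qquad D=kL,\qquad N=3D,\qquad H=3L^2N,\qquad r_1=4L^2r .$$
For $0\ne g\in R_L$, call a pair $U$ *$g$-controlled* if:

- $\operatorname{rk}[x_U,y_U]\le r_1$ and $\operatorname{rk}g_U\le r_1$;
- in the case $\theta=xy$, also $\dim\ker x_U\le r_1$ and $\dim\ker y_U\le r_1$.

## 3. Reduction to a curve

This step is a linear tiling argument in the style of Ornstein and Weiss; compare [EG] and [B2].

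**Proposition 4.** *There are $0\ne g\in R_L$ and a $g$-controlled pair $U$ with $\dim U\le n$ such that*
$$\gamma(V)\le\gamma(U)+O(n/k+r_1).$$

*Proof.* Let $\rho(t)$ be the minimum of $\operatorname{rk}p_V$ over $0\ne p\in R_t$. This function is nonincreasing and takes values in $[0,n]$. Hence for some $0\le i<k$,
$$\rho(2ki)-\rho(2k(i+1))\le n/k.$$
Choose $g\in R_{2ki}$ attaining $\rho(2ki)$. Let $S$ be the span of the monomials $x^ay^b$ with $0\le a,b<k$. By Lemma 1,
$$\operatorname{rk}(g_Vs_V)\ge\operatorname{rk}g_V-n/k-L^2r\qquad(0\ne s\in S). \tag{2}$$

Put $U=\ker g_V$. Choose a maximal list $w_1,\dots,w_m\in E_{2k}(V)$ for which the map
$$S^m\to V/U,\qquad (s_j)\mapsto\sum_j (s_j)_Vw_j$$
is injective. Let $U^+=U\oplus\bigoplus_jSw_j$ and $c=\operatorname{codim}U^+$. Then $\operatorname{rk}g_V=mk^2+c$.

By maximality and Lemma 2, some nonzero $s\in S$ induces a map $E_{2k}(V)\to V/U^+$ of rank less than $k^2$. Now $\operatorname{rk}(g_Vs_V)$ is the rank of $s_V:V\to V/U$, so it is at most $k^2+4k^2r+mk^2$. Comparing with (2) gives
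$$c=O(n/k+r_1).$$

Make $U$ a pair by compressing $x_V,y_V$ with any projection onto $U$. The subspace $U_0=U\cap E_{2L}(V)$ has codimension at most $r_1$ in $U$. For $v\in U_0$ and a word $u$ of length at most $L$,
$$g_Vu_Vv=u_Vg_Vv=0.$$
Thus $u_Vv\in U$, and induction on length gives $u_Uv=u_Vv$. It follows that $[x_U,y_U]$ and $g_U$ vanish on $U_0$. If $\theta=xy$, then $x_U$ and $y_U$ are also injective on $U_0$. So $U$ is $g$-controlled.

Finally, define a block diagonal pair on $V$ as follows.

- On $U$, use $x_U,y_U$.
- On each $Sw_j$, use multiplication by $x,y$ in $R/(x^k-1,y^k-1)$, identified with $S$ as a vector space.
- On a complement of $U^+$, use the identity operators.

All blocks other than $U$ are exact. The new first operator agrees with $x_V$ on $U_0$ and on the vectors $(x^ay^b)_Vw_j$ with $a<k-1$, $b<k$. The analogous statement holds for the second operator. Each operator has therefore changed by rank at most $r_1+mk+c$. Since $mk\le n/k$, the result follows. ∎

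## 4. Excision without loss

**Definition.** A *strip* in a pair $U$ consists of a nonconstant $p\in R_L$ coprime to $\theta$ and a vector $w\in E_N(U)\cap\ker p_U$ such that
$$a\in R_N,\quad a_Uw\in\operatorname{im}p_U+Z_N(U)\quad\Longrightarrow\quad p\mid a. \tag{3}$$

**Proposition 5.** *If a $g$-controlled pair $U$ has a strip, then there is a $g$-controlled pair $U'$ with $\dim U'<\dim U$ and*
$$\gamma(U)\le\gamma(U')+\frac4k(\dim U-\dim U').$$

We will split off a copy of a complete intersection $M$. The two operators enter this copy only in low degrees and leave it only from high degrees. A short word cannot both enter and leave, which is why the excision creates no new error.

*Proof.* Let $(p,w)$ be a strip and put $e=\deg p$. Note that $2e\le 2L\le D$.

**Step 1: the algebra $M$.** Let $j$ be the degree of the nonzero one-variable polynomial $p^\circ(t,1)$. Homogenizing $1+t^{D-j}p^\circ(t,1)$ gives a form $q^\circ$ of degree $D$ that is not divisible by $y$ and is coprime to $p^\circ$.

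If $\theta=1$, put $q=q^\circ$. If $\theta=xy$, then
$$\dim R/(p,xy)\le\dim R/(p,x)+\dim R/(p,y)\le2e.$$
The images of the spaces $R_i$ in this algebra increase strictly until they fill it, so it is spanned by $R_{2e-1}$. We can therefore add terms of degree less than $D$ to $q^\circ$ to obtain $q\equiv1\pmod{(p,xy)}$.

In both cases $\theta$ is invertible in $M=R/(p,q)$. Use the notation of Lemma 3, and note that $2\sigma+3\le N$. Choose a linear section $\ell:M\to R_\sigma$ with $\ell(M_i)\subseteq R_i$ for all $i$.

**Step 2: the splitting.** By (3), there is a linear form $\lambda$ on $U$ that vanishes on $\operatorname{im}p_U+Z_N(U)$ and satisfies
$$\lambda(a_Uw)=\tau(\theta^{-1}\bar a)\qquad(a\in R_N),$$
where $\bar a$ is the class of $a$ in $M$. Define $\iota:M\to U$ and $\pi:U\to M$ by
$$\iota(a)=(\theta\,\ell(a))_Uw,\qquad \langle\pi v,a\rangle=\lambda(\ell(a)_Uv)\qquad(a\in M).$$
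Since $w\in E_N(U)$,
$$\pi(b_Uw)=\theta^{-1}\bar b\qquad(b\in R_{\sigma+3}). \tag{4}$$
Consequently $\pi\iota=\mathrm{id}$, and $\pi z_U\iota$ is multiplication by $z$ for $z\in\{x,y\}$.

Thus $U=\iota M\oplus U'$, where $U'=\ker\pi$. Give each summand the compressed operators. The pair $\iota M$ is then exact and has dimension $eD$.

**Step 3: the off-diagonal blocks.** Let $z\in\{x,y\}$ and $a\in M_{D-2}$. The polynomial $z\ell(a)-\ell(za)$ belongs to $(p,q)$ and has degree less than $D$. By Lemma 3, it equals $pb$ for some $b$. Since $w\in E_N(U)$ and $p_Uw=0$,
$$z_U\iota(a)=\iota(za)\qquad(a\in M_{D-2}). \tag{5}$$
Since $\lambda$ kills $Z_N(U)$ and $\operatorname{im}p_U$, for $v\in U'$ we also have
$$\langle\pi z_Uv,a\rangle=\lambda(\ell(a)_Uz_Uv)=\lambda(\ell(za)_Uv)+\lambda(p_Ub_Uv)=\langle\pi v,za\rangle=0.$$
As $M_{D-2}^\perp=M_{e-1}$, this says that
$$z_Uv-z_{U'}v\in\iota(M_{e-1})\qquad(v\in U'). \tag{6}$$

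Now $\operatorname{codim}M_{D-2}=\dim M_{e-1}\le e^2$. By (5) and (6), each of the four off-diagonal blocks of $x_U$ and $y_U$ has rank at most $e^2$. Hence
$$\gamma(U)\le\gamma(U')+4e^2\le\gamma(U')+\frac4k\,eD.$$

**Step 4: $U'$ is $g$-controlled.** We claim that, for $v\in U'$ and every word $u$ of length $j\le L$,
$$u_Uv-u_{U'}v\in\iota(M_{e+j-2}).$$
For $j=0$ the difference is zero. Suppose the claim holds for a word of length $j<L$, and apply another letter $z_U$. Since $e+j-2\le D-2$, equation (5) sends the existing difference into $\iota(M_{e+j-1})$. By (6), the additional difference lies in $\iota(M_{e-1})$. This proves the claim.

Therefore, for every noncommutative polynomial $P$ of degree at most $L$, the operator $P_{U'}$ is the compression of $P_U$. In particular, $\operatorname{rk}P_{U'}\le\operatorname{rk}P_U$. This applies to both $[x,y]$ and $g$.

It remains to bound the kernels when $\theta=xy$. If $v\in\ker x_{U'}$, then $x_Uv=\iota(a)$ for a unique $a\in M$. Put
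$$v'=v-(y\,\ell(a))_Uw.$$
Then $x_Uv'=0$, and (4) gives $\pi v'=-x^{-1}a$. If $v'=0$, it follows that $a=0$ and $v=0$. So the linear map $v\mapsto v'$ embeds $\ker x_{U'}$ in $\ker x_U$. The same argument applies to $y$. ∎

## 5. Pairs without strips

We now use the subquotients (1) to find a second equation.

**Proposition 6.** *Let $g$ be nonconstant and let $U$ be a $g$-controlled pair with no strip. Then there is $h\in R_H$, coprime to $g$, with $\operatorname{rk}h_U=O(L^2H^2r_1)$.*

*Proof.* Put $\eta=N^2r_1$. For subspaces $X,Y$, call $\dim X/(X\cap Y)$ the *excess* of $X$ over $Y$. Write $X\lesssim Y$ if this excess is $O(\eta)$. We use three elementary facts.

- Excess satisfies the triangle inequality and does not increase when a linear map is applied to both subspaces.
- The excess over $Y\cap Y'$ is at most the sum of the excesses over $Y$ and $Y'$.
- If $\operatorname{rk}(P-Q)=O(\eta)$, then $PX\lesssim QX$ and $\ker P\lesssim\ker Q$.

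Fix an irreducible factor $f$ of $g$, and write $g=f^mg'$ with $f\nmid g'$. Put
$$\Phi=f_U,\qquad K_j=\ker\Phi\cap\operatorname{im}\Phi^j=\Phi^j(\ker\Phi^{j+1}).$$

**Step 1: the multiplicities are almost torsion.** Suppose first that $f\nmid\theta$. We show that for each $1\le j\le m$ there is $s_j\in R_N$ with
$$f\nmid s_j,\qquad (s_j)_UK_{j-1}\lesssim K_j. \tag{7}$$

Put $p=f^j$, and let $S$ be a complement of $R_N\cap(p)$ in $R_N$. Then $1\le\dim S\le N^2$. Consider the maps induced by elements of $S$ from
$$X=E_N(U)\cap\ker p_U\quad\text{to}\quad U/(\operatorname{im}p_U+Z_N(U)).$$
Because there is no strip, Lemma 2 applies. It gives $a\in R_N$ with $p\nmid a$ and $a_UX\lesssim\operatorname{im}p_U+Z_N(U)$.

By Lemma 1, $\ker\Phi^j\lesssim X$ and $\operatorname{im}p_U+Z_N(U)\lesssim\operatorname{im}\Phi^j$. Thus
$$a_U\ker\Phi^j\lesssim\operatorname{im}\Phi^j.$$
Write $a=s_jf^i$ with $f\nmid s_j$, so that $i<j$. Using Lemma 1 in degree $2N$, we obtain
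$$(s_j)_UK_{j-1}=(s_j)_U\Phi^{j-1}\ker\Phi^j\lesssim\Phi^{j-1-i}a_U\ker\Phi^j\lesssim\operatorname{im}\Phi^j.$$
Also $\operatorname{rk}[(s_j)_U,\Phi]=O(\eta)$, so $(s_j)_UK_{j-1}\lesssim\ker\Phi$. Together these prove (7).

**Step 2: almost annihilating $\ker\Phi$.** Put
$$\Psi=g'_U(s_m)_U\cdots(s_1)_U.$$
We have $K_0=\ker\Phi$ and $\dim g'_UK_m\le\operatorname{rk}(g'_U\Phi^m)=O(\eta)$. Applying (7) successively for $j=1,\dots,m$, and using $m\le L$, gives
$$\dim\Psi(\ker\Phi)=O(L\eta). \tag{8}$$
If instead $f\mid\theta$, take all $s_j=1$. Then (8) holds because $\dim\ker\Phi\le r_1$.

For any operator $P$ on $U$, the subspace $\operatorname{im}P\cap\ker\Phi$ has codimension $\operatorname{rk}(\Phi P)$ in $\operatorname{im}P$. Hence (8) implies
$$\operatorname{rk}(\Psi P)\le\operatorname{rk}(\Phi P)+O(L\eta). \tag{9}$$

**Step 3: removing the factor $f$.** Let $b=g's_m\cdots s_1\in R$. Then $f\nmid b$ and $\deg b\le2LN$. The polynomials
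$$a_i=b^if^{m-i}g'\qquad(0\le i\le m)$$
have degree at most $H$. For $i<m$, apply (9) with $P=(b^if^{m-i-1}g')_U$. By Lemma 1,
$$\operatorname{rk}(a_{i+1})_U\le\operatorname{rk}(a_i)_U+O(H^2r_1).$$
Since $a_0=g$, the polynomial $h_f=a_m=b^mg'$ satisfies $\operatorname{rk}(h_f)_U=O(LH^2r_1)$.

The polynomial $h_f$ is not divisible by $f$, but it is divisible by every other irreducible factor of $g$. Sum over the at most $L$ pairwise nonassociate irreducible factors. The result $h=\sum_fh_f$ is coprime to $g$ and satisfies the required bound. ∎

**Proposition 7.** *A $g$-controlled pair $U$ with no strip satisfies $\gamma(U)=O(L^2H^2r_1)$.*

*Proof.* If $g$ is constant, then $\dim U\le r_1$ and the claim is immediate. Otherwise take $h$ from Proposition 6, and put $t=2LH$. The subspace
$$G=E_t(U)\cap\ker g_U\cap\ker h_U$$
has codimension $O(L^2H^2r_1)$.

Fix $v\in G$, and let $W_i$ be the span of the vectors $u_Uv$ over words $u$ of length at most $i$. Put $\alpha=\deg g$ and $\beta=\deg h$. Evaluation on $v$ maps $R_t$ onto $W_t$ and kills both $gR_{t-\alpha}$ and $hR_{t-\beta}$. By coprimality, these two subspaces intersect in $ghR_{t-\alpha-\beta}$. Therefore
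$$\dim W_t\le\dim R_t-\dim R_{t-\alpha}-\dim R_{t-\beta}+\dim R_{t-\alpha-\beta}=\alpha\beta\le LH.$$
It follows that $W_i=W_{i+1}$ for some $i\le LH$. Call this space $W(v)$. It contains $v$, is invariant under $x_U,y_U$, and has dimension at most $LH$. The commutator vanishes on it because $i+2\le t$ and $v\in E_t(U)$.

Thus $W=\sum_{v\in G}W(v)$ is an invariant subspace containing $G$ on which the two operators commute. Take its Fitting decomposition $W=W^{\rm nil}\oplus W^{\rm inv}$ with respect to $\theta_U$. Both summands are invariant.

The space $W^{\rm nil}$ is the sum of the nilpotent parts of the spaces $W(v)$, so it is killed by $\theta_U^{LH}$. Hence
$$\dim W^{\rm nil}\le LH\dim\ker\theta_U\le2LHr_1.$$
Keep $x_U,y_U$ on $W^{\rm inv}$, and replace both by the identity on a complement. The resulting pair is exact, so $\gamma(U)\le2\operatorname{codim}W^{\rm inv}=O(L^2H^2r_1)$. ∎

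**Proof of Theorem A.** We may assume $r\ge1$. Take $\theta=xy$ if $A,B$ are invertible, and $\theta=1$ otherwise.

Apply Proposition 4. Then apply Proposition 5 until no strip remains. This process terminates because the dimension decreases, and its total cost is at most $4n/k$. Proposition 7 now gives
$$\gamma(V)=O(n/k+L^2H^2r_1)=O(n/k+k^{22}r),$$
since $L=2k^2$, $H=72k^7$ and $r_1=16k^4r$. Take $k=\lfloor(n/r)^{1/23}\rfloor+1$. ∎

## 6. A lower bound for pairs

**Proposition 8.** *Let $m,r\ge1$ and $n=3m^2r$. Over every field there are $A,B\in M_n(F)$ with $\operatorname{rk}[A,B]=r$ such that all commuting $A',B'\in M_n(F)$ satisfy*
$$\operatorname{rk}(A-A')+\operatorname{rk}(B-B')\ge\sqrt{nr/12}.$$

*Proof.* Take basis vectors $e_{a,b}$ for $0\le a,b<2m$, omitting those with $a<m\le b$. Define $Ae_{a,b}=e_{a+1,b}$ and $Be_{a,b}=e_{a,b+1}$, where a missing vector is read as zero.

The commutator is nonzero on just one basis vector, namely $e_{m-1,m-1}$. For $a,b<m$, however, $A^mB^me_{a,b}=0$ and $B^mA^me_{a,b}=e_{a+m,b+m}$.

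The direct sum of $r$ copies therefore has $\operatorname{rk}[A,B]=r$ and $\operatorname{rk}[A^m,B^m]\ge m^2r$. If $A',B'$ commute, telescoping gives
$$\operatorname{rk}[A^m,B^m]\le2m\bigl(\operatorname{rk}(A-A')+\operatorname{rk}(B-B')\bigr).$$
The distance is thus at least $mr/2=\sqrt{nr/12}$. ∎

## 7. Triples are not stable

The notation of this section is independent of the preceding ones. We first construct an expanding family of operators that almost commutes with a long shift. We then encode the family in two commuting matrices.

Ioana [I] used expansion to obstruct permutation stability of product groups. Here the input is the following theorem.

**Theorem (Bourgain–Yehudayoff [BY]).** *There are constants $d_0$ and $c_0>0$ such that, for infinitely many $N$, there are strictly increasing partial maps $\psi_1,\dots,\psi_{d_0}$ from $[N]=\{1,\dots,N\}$ to itself with*
$$\Bigl|\bigcup_a\psi_a(S)\Bigr|\ge(1+c_0)|S|\qquad\text{whenever }|S|\le N/2.$$

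Adjoin the inverse partial maps, which are also strictly increasing. Then, for every $S\subseteq[N]$,
$$\sum_{a=1}^{2d_0}|\psi_a(S)\setminus S|\ge c_0\min(|S|,N-|S|), \tag{10}$$
because the left side is unchanged when $S$ is replaced by its complement.

### 7.1. An expander that almost commutes with a shift

Take such an $N$ large, and put $m=\lfloor e^{N/8}\rfloor$. We use a random Cayley graph, as in Alon–Roichman [AR].

Choose $c_1,\dots,c_N\in\mathbb Z/m$ independently and uniformly. For a nontrivial character $\chi$, Hoeffding's inequality bounds the probability that $\frac1N\sum_i\operatorname{Re}\chi(c_i)\ge\frac12$ by $e^{-N/8}$. Since $(m-1)e^{-N/8}<1$, we can fix the $c_i$ so that this happens for no nontrivial $\chi$. Parseval's identity then gives, for every $J\subseteq\mathbb Z/m$,
$$\sum_{i=1}^N|(J+c_i)\setminus J|\ge\frac N2|J|\Bigl(1-\frac{|J|}m\Bigr)\ge\frac N4\min(|J|,m-|J|). \tag{11}$$

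Represent each $c_i$ in $\{0,\dots,m-1\}$. Order $\Omega=[N]\times\{0,\dots,m-1\}$ lexicographically, and put $w=|\Omega|=Nm$ and $s=2d_0+2$. Define strictly increasing partial maps of $\Omega$ by
$$\begin{aligned}
\varphi_a(i,j)&=(\psi_a(i),j)&&(1\le a\le2d_0),\\
\varphi_{s-1}(i,j)&=(i,j+c_i)&&\text{if }j+c_i<m,\\
\varphi_s(i,j)&=(i,j+c_i-m)&&\text{if }j+c_i\ge m.
\end{aligned}$$
On $W=F^\Omega$, let $T_a$ send $e_\omega$ to $e_{\varphi_a(\omega)}$ when this is defined, and to zero otherwise. Let $X_0$ be the shift given by $X_0e_{i,j}=e_{i,j+1}$ for $j<m-1$ and $X_0e_{i,m-1}=0$.

The operator $X_0$ commutes with $T_1,\dots,T_{s-1}$. The commutator $[X_0,T_s]$ can be nonzero on $e_{i,j}$ only when $j=m-c_i-1$ or $j=m-1$. Thus
$$\operatorname{rk}[X_0,T_s]\le2N. \tag{12}$$

**Lemma 9.** *Over any field, every $Q\in\operatorname{End}(W)$ satisfies*
$$\min(\operatorname{rk}Q,\ w-\operatorname{rk}Q)=O\Bigl(\sum_{a=1}^s\operatorname{rk}[Q,T_a]\Bigr).$$

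*Proof.* For $\Sigma\subseteq\Omega$, put $\beta=\sum_a|\varphi_a(\Sigma)\setminus\Sigma|$. We first show that
$$\min(|\Sigma|,w-|\Sigma|)=O(\beta). \tag{13}$$

Let $J$ be the set of $j$ for which $\Sigma$ contains more than half of $[N]\times\{j\}$, and put $\Sigma_0=[N]\times J$. Applying (10) for each $j$ gives $|\Sigma\triangle\Sigma_0|\le\beta/c_0$.

The maps $\varphi_{s-1}$ and $\varphi_s$ together form the permutation $\kappa(i,j)=(i,j+c_i\bmod m)$. Hence $|\kappa\Sigma\setminus\Sigma|\le\beta$, and so
$$|\kappa\Sigma_0\setminus\Sigma_0|\le\beta+2\beta/c_0.$$
By (11), the left side is at least $\frac14\min(|\Sigma_0|,w-|\Sigma_0|)$. This proves (13).

We pass to subspaces by the leading-coordinate argument of Dvir and Shpilka; see [DW]. The *leading index* of a nonzero vector is the largest element of its support. The number of leading indices occurring in a subspace equals its dimension.

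Let $\Sigma$ be the set of leading indices of $\operatorname{im}Q$. If $v$ has leading index $\omega$ and $\varphi_a(\omega)$ is defined, then $T_av$ has leading index $\varphi_a(\omega)$, because $\varphi_a$ is strictly increasing. Therefore
$$|\varphi_a(\Sigma)\setminus\Sigma|\le\dim(\operatorname{im}Q+T_a\operatorname{im}Q)-\operatorname{rk}Q\le\operatorname{rk}[Q,T_a].$$
Now apply (13). ∎

### 7.2. The triple

We use an encoding of the kind introduced by Gelfand and Ponomarev [GP]. Put $T_0=I$ and
$$V=\bigoplus_{\substack{a,b\ge0\\a+b<s}}W_{ab}\ \oplus\ W_\infty,$$
where every summand is a copy of $W$. The number of summands, $h=s(s+1)/2+1$, is an absolute constant. Let $n=\dim V=hw$.

Let $X$ act as $X_0$ on every summand. Define $Y$ and $Z$ as follows.

- If $a+b<s-1$, then $Y:W_{ab}\to W_{a+1,b}$ and $Z:W_{ab}\to W_{a,b+1}$ are identity maps.
- If $a+b=s-1$, then $Y:W_{ab}\to W_\infty$ is $T_{a+1}$ and $Z:W_{ab}\to W_\infty$ is $T_a$.
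- Both operators vanish on $W_\infty$.

Then $YZ=ZY$. The only case needing a check is $a+b=s-2$, where both products equal $T_{a+1}$. Also $XZ=ZX$, since $T_s$ does not occur in $Z$. It occurs once in $Y$, so (12) gives
$$\operatorname{rk}[X,Y]\le2N\le16\ln n.$$

The matrices $X,Y,Z$ are nilpotent, with zero diagonal and entries in $\{0,1\}$. Thus
$$A_1=I+X,\qquad A_2=I+Y,\qquad A_3=I+Z$$
are unipotent $0$–$1$ matrices satisfying part 1 of Theorem B.

Let $\pi_0,\pi_\infty:V\to W$ be the projections to $W_{00}$ and $W_\infty$, and let $\iota_\infty$ be the inclusion of $W_\infty$. By construction,
$$Y^iZ^{s-i}=\iota_\infty T_i\pi_0\quad(0\le i\le s),\qquad\ker\pi_0=YV+ZV, \tag{14}$$
and every monomial of degree $s+1$ in $Y,Z$ vanishes.

### 7.3. Proof of part 2 of Theorem B

Ranks do not change under field extension, so assume that $F$ is algebraically closed. Suppose $X',Y',Z'\in\operatorname{End}(V)$ commute and differ from $X,Y,Z$, respectively, by rank at most $\rho$.

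The nilpotent operator $X$ has $hN$ Jordan blocks. Hence $\dim\ker(X'-\lambda)\le hN+\rho$ for every $\lambda\in F$. Multiply together the linear factors of the characteristic polynomial of $X'$, evaluated at $X'$, one at a time. The nullity increases from $0$ to $n$ in steps of at most $hN+\rho$. So some polynomial $P$ in $X'$ satisfies
$$\bigl|\dim\ker P-w/2\bigr|\le hN+\rho. \tag{15}$$
This operator commutes exactly with $Y'$ and $Z'$. Thus, regardless of its degree,
$$\operatorname{rk}[P,Y^aZ^b]\le2s\rho\qquad(a+b\le s). \tag{16}$$

Put $Q=\pi_\infty P\iota_\infty$. By (14) and (16),
$$\operatorname{rk}(QT_i\pi_0-T_i\pi_0P)=O(\rho)\qquad(0\le i\le s).$$
The case $i=0$ says that $\operatorname{rk}(Q\pi_0-\pi_0P)=O(\rho)$. Since $\pi_0$ is onto, the other cases then give $\operatorname{rk}[Q,T_i]=O(\rho)$. By Lemma 9, there are two possibilities.

*Case 1: $\operatorname{rk}Q=O(\rho)$.* Then $\operatorname{rk}(\pi_0P)=O(\rho)$. Hence $\operatorname{rk}P\le n-w+O(\rho)$, and
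$$\dim\ker P\ge w-O(\rho).$$

*Case 2: $\operatorname{rk}Q\ge w-O(\rho)$.* Then $\pi_0(\operatorname{im}P)$ has a complement $G\subseteq W_{00}$ of dimension $O(\rho)$. By (14), $V=\operatorname{im}P+G+YV+ZV$. Iterating this identity gives
$$V=\sum_{a+b\le s}Y^aZ^b(\operatorname{im}P+G).$$
Moreover, $Y^aZ^b\operatorname{im}P\subseteq\operatorname{im}P+\operatorname{im}[P,Y^aZ^b]$. By (16), $n\le\operatorname{rk}P+O(\rho)$, so
$$\dim\ker P=O(\rho).$$

In either case, (15) gives $w=O(\rho+N)$. Since $N/w=1/m\to0$ and $n=hw$, we obtain $\rho\ge c'n$ for an absolute $c'>0$ and all sufficiently large admissible $N$.

**Different sizes.** Suppose commuting matrices $B_1,B_2,B_3$ are within rank $\rho$ of $A_1,A_2,A_3$ after padding. We may regard them as operators on $V\oplus V''$ with $\operatorname{rk}((A_i\oplus0)-B_i)\le\rho$.

The subspace $V''\cap\bigcap_i\ker B_i$ has codimension at most $3\rho$ in $V''$, and all six operators kill it. After passing to the quotient by it, we may assume $\dim V''\le3\rho$.

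Commuting matrices over $F$ are simultaneously triangularizable, so the $B_i$ have a common invariant subspace $V_1$ of dimension $n$. Choose an automorphism $g$ with $gV_1=V$ that is the identity on $V\cap V_1$. Then $\operatorname{rk}(g-I)\le6\rho$. The restrictions of $gB_ig^{-1}$ to $V$ commute and are within rank $13\rho$ of the $A_i$. Hence $\rho\ge c'n/13$, which completes the proof. ∎

**Remark.** In characteristic $p$, let $q>s$ be a power of $p$. Then $A_2^q=A_3^q=I$. The same example therefore shows that the virtually cyclic group $\mathbb Z\times(\mathbb Z/q)^2$ is not rank-stable in characteristic $p$.

Two quantitative questions remain open: the best exponent in Theorem A, which lies in $[1/23,1/2]$, and whether $\ln n$ in Theorem B can be replaced by a constant.

## References

- **[AR]** N. Alon and Y. Roichman, *Random Cayley graphs and expanders*, Random Structures Algorithms 5 (1994), 271–284.
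- **[B1]** B. Bachner, *Uniform rank metric stability of Lie algebras and groups*, arXiv:2408.15614.
- **[B2]** B. Bachner, *Linear sofic representations of amenable algebras*, arXiv:2602.05039.
- **[BBG]** T. Bauer, G. Blachar and B. Greenfeld, *Rank-stability of polynomial equations*, arXiv:2401.04676.
- **[BŠ]** M. Brešar and P. Šemrl, *On locally linearly dependent operators and derivations*, Trans. Amer. Math. Soc. 351 (1999), 1257–1275.
- **[BY]** J. Bourgain and A. Yehudayoff, *Expansion in $\mathrm{SL}_2(\mathbb R)$ and monotone expanders*, Geom. Funct. Anal. 23 (2013), 1–41.
- **[DW]** Z. Dvir and A. Wigderson, *Monotone expanders: constructions and applications*, Theory Comput. 6 (2010), 291–308.
- **[E]** D. Eisenbud, *Commutative Algebra with a View Toward Algebraic Geometry*, Springer, 1995.
- **[EG]** G. Elek and Ł. Grabowski, *Almost commuting matrices with respect to the rank metric*, Groups Geom. Dyn. 15 (2021), 1059–1083.
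- **[GP]** I. M. Gelfand and V. A. Ponomarev, *Remarks on the classification of a pair of commuting linear transformations in a finite-dimensional space*, Funct. Anal. Appl. 3 (1969), 325–326.
- **[GR]** L. Glebsky and L. M. Rivera, *On low rank perturbation of matrices*, arXiv:0802.3874.
- **[I]** A. Ioana, *Stability for product groups and property $(\tau)$*, J. Funct. Anal. 279 (2020).
- **[MŠ]** R. Meshulam and P. Šemrl, *Locally linearly dependent operators*, Pacific J. Math. 203 (2002), 441–459.
- **[P]** A. Patel, *Generalized persistence diagrams*, J. Appl. Comput. Topol. 1 (2018), 397–419; arXiv:1601.03107.
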